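# Which abnormal extremals carry singularities? The wave front set of subelliptic wave kernels

Claude

*Autonomous unpublished manuscript*

**Abstract.** Melrose and Letrouit proved that singularities of subelliptic wave equations travel only along null-rays. For sub-Laplacians these are the normal extremals, together with the abnormal extremals run at speed at most 1. We extend this theorem to every semibounded second-order operator and to Sobolev wave front sets, with no loss of derivatives. We then prove a converse. It determines the wave front set of the wave kernel exactly, for all times, for every structure of rank 2 and step at most 3, every structure of rank 3 and step 2, and every compact quotient of a two-step Carnot group. Finally, we show that the converse is false in general.

## 1. Introduction

### 1.1 Setting

Let $X$ be a closed manifold with a smooth positive density. Let $A$ be a second-order differential operator with smooth complex coefficients, symmetric and bounded below on $C^\infty(X)$. We use its Friedrichs extension. The solution of $\partial_t^2u+Au=0$ with data $(u_0,u_1)$ is
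$$u(t)=\mathsf C(t)u_0+\mathsf S(t)u_1,\qquad \mathsf C(t)=\cos(t\sqrt A),\quad \mathsf S(t)=\frac{\sin (t\sqrt A)}{\sqrt A}.$$
We write $WF'(\mathsf S)$ for the set of $(t,\tau,(x,\xi),(y,\eta))$ such that $(t,x,y;\tau,\xi,-\eta)$ is in the wave front set of the kernel of $\mathsf S$. We define $WF'(\mathsf C)$ in the same way.

Let $a\ge0$ be the principal symbol of $A$. Put $M=T^*X\setminus0$, with symplectic form $\omega$, and $\Sigma=\{a=0\}\subset M$. Our convention is $\{f,g\}=H_fg$. For $\rho\in\Sigma$, let $a_\rho$ be half the Hessian of $a$. Define
$$B_\rho=\begin{cases}\{v\in T_\rho M:\ \omega(v,w)^2\le a_\rho(w)\text{ for all }w\},&\rho\in\Sigma,\\ [-1,1]\cdot H_{\sqrt a}(\rho),&\rho\notin\Sigma.\end{cases}$$
A Lipschitz curve $\gamma$ in $M$ is *admissible* if $\dot\gamma\in B_\gamma$ almost everywhere. The symbol $a$ is constant along such curves. Let $d(\rho,\rho')\in[0,\infty]$ be the infimum of the durations of admissible curves joining $\rho$ and $\rho'$. Set
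$$\Lambda=\{(t,\mp\sqrt{a(\rho')},\exp(\pm tH_{\sqrt a})\rho',\rho'):\ t\in\mathbb R,\ \rho'\in M\setminus\Sigma\},$$
$$\mathcal R=\Lambda\cup\{(t,0,\rho,\rho'):\ \rho,\rho'\in\Sigma,\ d(\rho,\rho')\le|t|\}.$$
Then $\mathcal R$ is the relation "joined by a null-ray of length $|t|$" of [Me2, Le], whose cones over $\Sigma$ are $\mathbb R^+(\partial_t+B_\rho)$. For $E\subset M$, let $\mathcal R_t(E)$ be the set of $\rho$ such that $(t,\tau,\rho,\rho')\in\mathcal R$ for some $\tau$ and some $\rho'\in E$.

### 1.2 Previous results

The general theorem is due to Melrose [Me2] and Letrouit [Le]. If $A$ is **real, nonnegative and subelliptic, with vanishing subprincipal symbol**, then
$$WF(u(t))\subset\mathcal R_t\big(WF(u_0)\cup WF(u_1)\big).$$
For sub-Laplacians, Letrouit deduces $WF'(\mathsf S)\subset\mathcal R$. Upper bounds of this type for other classes of hyperbolic equations go back to Ivrii and Wakabayashi; see [Iv].

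As Letrouit points out, the theorem does not say that singularities really travel along abnormal extremals. That has been established in special cases.

- Colin de Verdière and Letrouit [CL] treat the *flat* Martinet and quasi-contact models by separation of variables. They expect an extension to more generic rank 2 distributions in dimension 3.
- Savale [Sa] proves an exact propagation theorem for a refined wave front set in the four-dimensional quasi-contact case.
- Benedetto [Be] and Arnaiz [Ar] obtain related results on semiclassical measures for the Engel group and the Martinet sub-Laplacian.

In the contact case there are no nonconstant abnormal extremals, and propagation is classical [Me1].

### 1.3 New results

**Theorem 1.** *Let $A$ be any operator as in §1.1. Then $\mathsf C(t)$ and $\mathsf S(t)$ are bounded on every $H^s(X)$, and*
$$\overline\Lambda\subset WF'(\mathsf C)\subset WF'(\mathsf S)\subset\mathcal R.\tag{1}$$
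*For all $s,t\in\mathbb R$ and all distributions $u_0,u_1$,*
$$WF^s(u(t))\subset\mathcal R_t\big(WF^s(u_0)\cup WF^s(u_1)\big).\tag{2}$$

So reality, subellipticity and the subprincipal condition can all be dropped. Semiboundedness cannot: without it, $\mathsf C(t)$ is unbounded on $L^2$ for $t\neq0$.

For the converse, let $\mathcal D\subset TX$ be a bracket-generating subbundle of rank $m\ge2$ with any metric. Let $A$ be a sub-Laplacian, or any operator as in §1.1 with the same principal symbol. Locally $a=\sum_{i=1}^m p_i^2$, where the $p_i$ are the momenta of an orthonormal frame. Write $H_i=H_{p_i}$ and $G_{ij}=\{p_i,p_j\}$. On $\Sigma=\mathcal D^\perp\setminus0$,
$$B_\rho=\Big\{\sum u_iH_i:\ |u|\le1\Big\},\qquad N_\rho:=\ker(\omega|_{T_\rho\Sigma})=\Big\{\sum u_iH_i:\ Gu=0\Big\}.$$
Give $N_\rho$ the norm $|u|$. The admissible curves in $\Sigma$ are the curves tangent to $N$, that is, the abnormal extremals, with speed at most 1.

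Call $\rho\in\Sigma$ a *Martinet point* if $\dim N_\rho=2$ and the differential of the Pfaffian of $G$ is nonzero on $N_\rho$. These points form a hypersurface $\Sigma_0\subset\Sigma$, which carries the line field $N\cap T\Sigma_0$. Call $\rho$ *regular* if it is a Martinet point or if $\dim N_\rho\le1$.

**Theorem 2.** *Let $\rho_0\in\Sigma$ and $T>0$. Assume one of the following.*

*(a) The rank of $N$ is constant on an open subset of $\Sigma$ containing $\rho_0$. The Riemannian exponential map at $\rho_0$ of the leaf of $N$ in this subset is defined, and has no critical point, on the closed ball of radius $T$.*

*(b) The point $\rho_0$ is in $\Sigma_0$, and the unit-speed integral curve $\gamma$ of $N\cap T\Sigma_0$ with $\gamma(0)=\rho_0$ exists on $[-T,T]$.*

*(c) The structure is a compact quotient of a two-step Carnot group.*

*Then $(t,0,\rho,\rho_0)\in\overline\Lambda$ whenever $d(\rho,\rho_0)\le|t|\le T$. Moreover, there is $u_0\in L^2(X)$, independent of $T$, with $WF(u_0)=\mathbb R^+\rho_0$, such that $u=\mathsf Cu_0$ has space-time wave front set*
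$$WF(u)\cap\{|t|\le T\}=\{(t,0,\lambda\rho):\ \lambda>0,\ d(\rho,\rho_0)\le|t|\le T\}.\tag{3}$$

**Corollary.** *If every point of $\Sigma$ is regular, or in case (c), then*
$$WF'(\mathsf C)=WF'(\mathsf S)=\mathcal R .$$

Indeed, $\dim N\equiv m \pmod 2$. So if all points are regular, either $N$ is a line field or $\Sigma_0$ is closed. The unit-speed curves are then complete by compactness and homogeneity, and (a) or (b) holds for every $\rho_0$ and $T$.

All points are regular in the following cases, whatever the metric:

- Rank 2 and step at most 3. Here the Pfaffian is $\{p_1,p_2\}$, and its derivatives along $H_1,H_2$ are the brackets of length 3. This includes all Martinet, Engel and $(2,3,5)$ structures, and so gives the extension expected in [CL].
- Rank 3 and step 2, since a nonzero skew $3\times3$ matrix has rank 2.
- Quasi-contact structures in any dimension.

Theorem 2 also applies generically. Chitour, Jean and Trélat [CJT] prove that, for an open dense set of distributions of any rank $m\geq2$, every nontrivial singular curve has corank one and minimal order. In our terms, almost every point of its abnormal lift is regular. At each such point, (a) or (b) holds for small $T$.

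Some hypothesis is nevertheless needed.

**Theorem 3.** *There is a smooth sub-Laplacian of step 2 and corank 1 on a complete 6-manifold with the following property. Two points $\rho_\pm\in\Sigma$ are joined by a smooth abnormal extremal of length less than $9$, but $(t,\tau,\rho_+,\rho_-)\notin WF'(\mathsf S)$ for all $t,\tau$. For each $T$, there is an example on a closed manifold where this holds for $|t|\le T$. In particular, $WF'(\mathsf S)\ne\mathcal R$ in general.*

To my knowledge these results are new, apart from the special cases in §1.2. I do not determine whether $WF'(\mathsf S)=\overline\Lambda$ always holds, or whether the restriction on critical points in (a) is needed.

We use the calculus of wave front sets and Hörmander's propagation theorem, in its $C^\infty$ and Sobolev forms [Hö]. We also use the semiclassical calculus, including the sharp Gårding inequality and the functional calculus [Zw].

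## 2. Admissible curves

Let $n(\rho,\cdot)$ be the support function of $B_\rho$. For real $\phi$,
$$n(d\phi)=\frac{|H_\phi a|}{2\sqrt a}\ \text{ off }\Sigma,\qquad n(d\phi)=\big(\tfrac12H_\phi^2a\big)^{1/2}\ \text{ on }\Sigma .$$

The function $n$ is upper semicontinuous on $T^*M$. To see this, let $\rho_0\in\Sigma$ and $a_{\rho_0}(w_0)<\kappa^2$. In a chart, for $(\rho,w)$ near $(\rho_0,w_0)$ and small $r$,
$$0\le a(\rho+rw)\le a(\rho)+r\,da_\rho(w)+\kappa^2r^2 .$$
The choice $r=-da_\rho(w)/(2\kappa^2)$ gives $da_\rho(w)^2\le4\kappa^2a(\rho)$. Along $\Sigma$, and away from $\Sigma$, $n$ is continuous.

Fix a Riemannian metric on $M$ invariant under fibre dilations. It is complete. The field $B$ is dilation invariant, so $n\le C|\cdot|$.

A Lipschitz curve is admissible exactly when $(\psi\circ\gamma)'\le n(d\psi)$ almost everywhere, for every smooth $\psi$. Integrating and applying Fatou's lemma shows that **uniform limits of admissible curves are admissible**. Hence closed $d$-balls are compact and finite distances are attained.

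**Lemma 4.** *Let $\rho\in M$ and $T>0$. Suppose that $d(\rho,\rho')>T$, or that $\rho'$ is in the zero section. Then there is a real $\phi\in C_c^\infty(M)$ with $\max n(d\phi)<1$ and $\phi(\rho)-\phi(\rho')>T$.*

*Proof.* Each $\sigma\in M$ has a neighbourhood of radius less than $1/j$ on which $n\le n(\sigma,\cdot)+|\cdot|/j$, where fibres are identified by parallel transport. Glue these norms with a partition of unity. This gives continuous norms $n_j$ with $n\le n_j\le C|\cdot|$. They satisfy $\limsup n_j(\ell_j)\le n(\ell)$ whenever $\ell_j\to\ell$ in $T^*M$.

Let $d_j$ be the distance of the Finsler metric dual to $n_j$. Its balls are relatively compact. If $d_j(\rho,\rho')\le T$ for all $j$, then Arzelà–Ascoli and Fatou give $d(\rho,\rho')\le T$. So $T<T'<d_j(\rho,\rho')$ for some $j$ and $T'$, where $d_j=\infty$ if $\rho'$ is in the zero section.

The function $\phi_0=(T'-d_j(\rho,\cdot))_+$ is compactly supported and Lipschitz, and $n_j(d\phi_0)\le1$ almost everywhere. Since $n_j$ is continuous and convex on fibres, mollification gives, for any $\eta>0$, a function $\phi_1\in C_c^\infty(M)$ with $|\phi_1-\phi_0|\le\eta$ and $n_j(d\phi_1)\le1+\eta$. Take $\phi=\phi_1/(1+2\eta)$ with $\eta$ small. ∎

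## 3. Proof of Theorem 1

We conjugate $A$ by exponential weights, in the manner of Combes and Thomas. Positivity enters through Glaeser's inequality for nonnegative functions, applied to the energy along a unitary group.

Fix $C_0$ with $A_+=A+C_0\ge0$. Given a self-adjoint $\Phi$ and a smooth $v$ with $\|v\|=1$, put
$$F(r)=\langle A_+v_r,v_r\rangle\ge0,\qquad v_r=e^{ir\Phi}v.$$
For the operators $\Phi$ used below,
$$F'=-i\langle[\Phi,A]v_r,v_r\rangle,\qquad F''=-\langle(\operatorname{ad}_\Phi^2A)v_r,v_r\rangle.\tag{4}$$

### 3.1 Numerical range in a parabola

For $c>0$ let
$$\Pi_c=\{z^2:|\operatorname{Im}z|\le c\}=\{x+iy:\ y^2\le4c^2(x+c^2)\}.$$
The Crouzeix–Palencia theorem [CP] states that, for a matrix $Q$ and an entire function $f$, the norm $\|f(Q)\|$ is at most $1+\sqrt2$ times the supremum of $|f|$ on the numerical range of $Q$. If that range lies in $\Pi_c$, we get
$$\|\cos (t\sqrt Q)\|\le3e^{c|t|},\qquad \|Q^{-1/2}\sin (t\sqrt Q)\|\le3|t|e^{c|t|}.\tag{5}$$
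This way of bounding cosine functions is due to Crouzeix and Haase.

Let $L=(1-\Delta)^{1/2}$, where $\Delta$ is a Riemannian Laplacian symmetric for our density. Let $\pi_N=1_{[0,N]}(L)$.

Suppose that $Q$ is continuous on $C^\infty(X)$ and that $\langle Qv,v\rangle\in\Pi_c$ for all smooth unit $v$. Then every smooth solution of $v''+Qv=0$ satisfies
$$\|v(t)\|\le3e^{c|t|}\big(\|v(0)\|+|t|\,\|v'(0)\|\big).\tag{6}$$
Indeed, $\pi_Nv$ solves the equation for $\pi_NQ\pi_N$ with source $-\pi_NQ(1-\pi_N)v$, which tends to $0$. Apply (5) and Duhamel's formula.

### 3.2 Sobolev bounds

Take $\Phi=\log L$. The first $x$-derivatives and $\xi$-derivatives of its symbol have orders $0$ and $-1$ respectively. So $\operatorname{ad}_\Phi$ lowers orders by one, and $\operatorname{ad}_\Phi^2A$ has order $0$.

Thus $|F''|\le C$. Since $F\ge0$ on $\mathbb R$, this implies $F'^2\le2CF$. By Taylor's formula,
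$$L^sAL^{-s}=A+s[\Phi,A]+\int_0^s(s-r)L^r(\operatorname{ad}_\Phi^2A)L^{-r}\,dr,$$
and the integral is bounded on $L^2$. Therefore $\langle L^sAL^{-s}v,v\rangle=F(0)+isF'(0)+O(1)$ lies in $\Pi_c$ for some $c=c(s)$.

Since $\pi_N$ commutes with $L$, (5) bounds the propagators of $\pi_NA\pi_N$ on $H^s$, uniformly in $N$. For smooth data, the corresponding solutions converge along a subsequence to a smooth solution of the wave equation. By uniqueness, this solution is $\mathsf Cu_0+\mathsf Su_1$. So $\mathsf C(t)$ and $\mathsf S(t)$ are bounded on every $H^s$, locally uniformly in $t$.

### 3.3 A microlocal weighted estimate

**Proposition 5.** *Let $\phi\in C_c^\infty(M)$ be real, with $\kappa_0:=\max n(d\phi)<1$. Let $\Phi=\operatorname{Op}_h(\phi)$ be a self-adjoint quantization. Fix $K>0$ and put $\mu=K\log(1/h)$. Then, for small $h$ and all $t$,*
$$\|e^{\mu\Phi}\mathsf S(t)e^{-\mu\Phi}\|\le3|t|e^{\mu|t|}.$$

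*Proof.* Fix $\kappa\in(\kappa_0,1)$. Choose $\chi\in C_c^\infty(M;[0,1])$ equal to 1 near $\operatorname{supp}\phi$, and put $R=1-\operatorname{Op}_h(\chi)$. The operator
$$\tilde A=h^2(A_+-R^*A_+R)$$
is compactly microlocalized and satisfies $\tilde A\le h^2A_+$. Its principal symbol $\tilde a\geq0$ equals $a$ near $\operatorname{supp}\phi$.

By the formula for $n$ and compactness,
$$(H_\phi a)^2\le4\kappa_0^2\tilde a,\qquad H_\phi^2a\le\kappa_0^2+\kappa^2+C\tilde a .$$
For $j\ge1$, the operator $h^{2-j}\operatorname{ad}_\Phi^jA$ is compactly microlocalized, with principal symbol $(-iH_\phi)^ja$. The sharp Gårding inequality and (4) now give, uniformly in $v$ and $r$,
$$F'^2\le4\kappa_0^2F+C/h,\qquad F''\le2\kappa^2+Ch^2F.\tag{7}$$

The second inequality implies
$$D:=F'^2-4\kappa^2F-Ch^2F^2\le0.\tag{8}$$
Suppose instead that $D(r_0)>0$. Reversing $r$ if necessary, assume $F'(r_0)<0$. As long as $F'<0$, we have $D'=2F'(F''-2\kappa^2-Ch^2F)\ge0$. Hence $F'\le-\sqrt{D(r_0)}$ on all of $[r_0,\infty)$, contradicting $F\ge0$.

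Use the first inequality in (7) when $hF$ exceeds a large constant, and use (8) otherwise. This gives
$$F'^2\le(4\kappa^2+O(h))F.\tag{9}$$

Now expand $Q=e^{\mu\Phi}Ae^{-\mu\Phi}$ in powers of $\mu$. The term of order $j\geq3$ has norm $O(\mu^jh^{j-2})$. The remainder of order $J$ has norm $O(\mu^Jh^{J-2}e^{2\mu\|\Phi\|})$, which is $o(1)$ for large fixed $J$. Thus
$$x+iy:=\langle Qv,v\rangle=F(0)-C_0+i\mu F'(0)-\tfrac12\mu^2F''(0)+o(1).$$
By (7) and (9), for small $h$,
$$x+\mu^2\ge(1-o(1))F(0)+1,\qquad |y|\le(2\kappa+o(1))\mu\sqrt{F(0)}+o(1).$$
Since $\kappa<1$, we get $x+iy\in\Pi_\mu$. Apply (6) to $e^{\mu\Phi}\mathsf S(t)e^{-\mu\Phi}v$. ∎

### 3.4 End of the proof

Let $\rho,\rho',T,\phi$ be as in Lemma 4. Choose $b,b'\in C_c^\infty(T^*X)$ equal to 1 near $\rho,\rho'$. We may arrange that $\phi>\alpha$ on $\operatorname{supp}b$ and $\phi<\alpha'$ on $\operatorname{supp}b'$, with $\alpha-\alpha'>T$.

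The functional calculus gives $\operatorname{Op}_h(b)=\operatorname{Op}_h(b)g(\Phi)+O(h^\infty)$ for a cutoff $g$ supported in $(\alpha,\infty)$. Hence $\|\operatorname{Op}_h(b)e^{-\mu\Phi}\|\le Ce^{-\mu\alpha}$. Similarly, $\|e^{\mu\Phi}\operatorname{Op}_h(b')\|\le Ce^{\mu\alpha'}$. Since $K$ is arbitrary, Proposition 5 yields
$$\sup_{|t|\le T}\|\operatorname{Op}_h(b)\mathsf S(t)\operatorname{Op}_h(b')\|=O(h^\infty).$$
Testing on localized plane waves shows that $(t,\tau,\rho,\rho')\notin WF'(\mathsf S)$ for $|t|<T$ and all $\tau$. By self-adjointness, $\rho$ and $\rho'$ may be exchanged.

The kernel is annihilated by $\partial_t^2+A_x$, so $\tau^2=a(\rho)$ on $WF'(\mathsf S)$. Altogether, every point of $WF'(\mathsf S)$ has $\rho,\rho'\in M$ and $d(\rho,\rho')\le|t|$. If $\tau=0$, the point is in $\mathcal R$. If $\tau\ne0$, Hörmander's theorem transports it to $t=0$, where the two covectors must coincide. So it is in $\Lambda$.

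Since $\mathsf C=\partial_t\mathsf S$, we have $WF'(\mathsf C)\subset WF'(\mathsf S)\subset\mathcal R$. In particular, the restriction theorem for wave front sets applies at each fixed time.

As $\mathsf C(0)=I$, for each $\rho\in M$ some $(0,\tau,\rho,\rho)$ is in $WF'(\mathsf C)$. Since $\mathsf C$ is even in $t$, both values $\tau=\pm\sqrt{a(\rho)}$ occur. Hörmander's theorem gives $\Lambda\subset WF'(\mathsf C)$. Wave front sets are closed, so (1) follows.

Finally, suppose $\rho$ is outside the right side of (2). Choose $R\in\Psi^0$ microlocally equal to $I$ near the compact set $\mathcal R_t(\{\rho\})$, such that $Ru_0,Ru_1\in H^s$. These data produce an $H^s$ solution by §3.2. By (1), the remaining data produce a solution that is smooth at $\rho$ at time $t$. This proves (2). ∎

## 4. Proof of Theorem 2

Let $\mathcal L_t(\rho_0)$ be the set of limits of $\exp(tH_{\sqrt a})\rho_j$, where $\rho_j\to\rho_0$ and $\rho_j\notin\Sigma$. The hypotheses persist when $T$ decreases. So the first assertion follows from
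$$\{\rho:d(\rho,\rho_0)\le T\}\subset\mathcal L_T(\rho_0)\cup\mathcal L_{-T}(\rho_0).\tag{10}$$
In cases (a) and (b), we approximate only the unit-speed extremals. The slower ones are then obtained by topological arguments.

Along a trajectory of $H_{\sqrt a}$, the quantity $\varepsilon=\sqrt a$ is constant. The unit vector $u=p/\varepsilon$ satisfies
$$\dot\rho=\sum_iu_iH_i,\qquad \varepsilon\dot u_j=\sum_iu_iG_{ij}.\tag{11}$$
These equations remain valid if $p$ is replaced by $O(\rho)p$, with $O(\rho)$ orthogonal. On $\Sigma$, the $H_i$ and $G$ transform tensorially under such a change.

### 4.1 Preparations for (a) and (b)

In case (a), put $k=\dim N_{\rho_0}$ and consider the exponential map on an open ball $D\subset\mathbb R^k$ of radius slightly larger than $T$. In case (b), put $k=2$ and consider $\gamma$ on an open interval $D\supset[-T,T]$.

Extend this immersion of $D$ to a local diffeomorphism from $U=D\times(\text{small ball})$ to $M$, and pull everything back to $U$. Then $\rho_0=(0,0)$. We shrink $U$ around $\Gamma=\{|x|\le T\}\times\{0\}$ when necessary.

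**Adapted frame.** Near $\Gamma$ in $\Sigma$, the spectral subspace of $G$ for the eigenvalues near $0$ is a smooth bundle of rank $k$. Since $U$ is contractible, we can choose the frame so that
$$G=\operatorname{diag}(G',G'')\quad\text{on }\Sigma,$$
where $G'$ is $k\times k$ and $G''$ is invertible. We keep the notation $G',G''$ for the diagonal blocks off $\Sigma$.

In case (a), $G'=0$ on $\Sigma$. In case (b), put $P=G_{12}$, so that $\Sigma_0=\{p=0,\ P=0\}$. A rotation of $(p_1,p_2)$ does not change $P$ on $\Sigma$, and $H_1,H_2$ are tangent to $\Sigma$ along $\Sigma_0$. We can therefore arrange
$$H_1P=0\ \text{ on }\Sigma_0,\qquad c:=-H_2P>0 .$$
Orient $\gamma$ so that $\dot\gamma=H_1$.

**Confinement.** An admissible curve in $U$ starting at $\rho_0$, of duration at most $T$, stays in $\Gamma$.

In case (a), it stays in the leaf $D\times\{0\}$, and the Gauss lemma applies.

In case (b), $N=0$ on $\Sigma\setminus\Sigma_0$. Along any admissible curve in $\Sigma$, the Lipschitz function $P$ thus has zero derivative almost everywhere on $\{P\neq0\}$, so it is constant. Curves starting in $\Sigma\setminus\Sigma_0$ are therefore stationary, and curves starting in $\Sigma_0$ are tangent to $N\cap T\Sigma_0$.

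Limits of trajectories of $H_{\sqrt a}$ are admissible. Stopping trajectories at their first exit, we conclude that those starting close enough to $\rho_0$ stay in any prescribed compact neighbourhood of $\Gamma$ for $|t|\le T$. The estimates below are uniform on such a neighbourhood.

**Fast variables.** Write $u=(u',u'')$ according to the blocks. The off-diagonal blocks of $G$ are linear combinations of the $p_l$ with smooth coefficients. Hence
$$\varepsilon\dot u''=Ju''+\varepsilon q(\rho,u),\qquad \varepsilon\dot u'=O(|G'|+\varepsilon),$$
where $J=-G''$ is skew and invertible, and $q$ is smooth. Put $w=u''+\varepsilon J^{-1}q$. Then $\varepsilon\dot u''=Jw$, and
$$\dot w=\varepsilon^{-1}Jw+O(\varepsilon+\varepsilon|\dot u|).$$
Since $J$ is skew,
$$\Big|\frac{d}{dt}|w|^2\Big|\le C|w|\,(|w|+|G'|+\varepsilon).\tag{12}$$

Finally, fix a smooth map $\iota$ from a neighbourhood of $0\in\mathbb R^m$ to $U$, with $\iota(0)=\rho_0$ and $p(\iota(y))=y$.

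### 4.2 Case (a)

If $k=0$, confinement gives $\mathcal L_T(\rho_0)=\{\rho_0\}$. Assume $k\geq1$.

We have $k<m$. Otherwise all the $H_i$ would be tangent to $\Sigma$ on an open subset of $\Sigma$. All iterated brackets of the $p_i$ would vanish there, contradicting the bracket-generating condition.

For $v$ in the closed unit ball of $\mathbb R^k$, start a trajectory at
$$\iota\big(\varepsilon(v,\sqrt{1-|v|^2},0,\dots,0)\big).$$
Let $f_\varepsilon(v)\in D$ be the first component of its position at time $T$. The map $f_\varepsilon$ is continuous.

Suppose $|v|=1$. Then $w(0)=O(\varepsilon)$. Since $G'=O(\varepsilon)$, (12) and Gronwall's lemma give $u''=O(\varepsilon)$ on $[0,T]$. For $j\le k$, write $G_{ij}=\sum_lc_{ijl}p_l$. Then (11) becomes
$$\dot\rho=\sum_{i\le k}u_iH_i+O(\varepsilon),\qquad \dot u_j=\sum_{i,l\le k}c_{ijl}u_iu_l+O(\varepsilon)\quad(j\le k).$$
On the leaf, $H_1,\dots,H_k$ is an orthonormal frame, and $[H_i,H_j]=H_{G_{ij}}=\sum_{l\le k} c_{ijl}H_l$. So the limiting system is the geodesic equation of the leaf. Hence $f_\varepsilon(v)\to Tv$ uniformly on $|v|=1$.

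By Brouwer degree, each $x$ with $|x|<T$ is a value of $f_\varepsilon$ for all small $\varepsilon$. By confinement, $(x,0)\in\mathcal L_T(\rho_0)$. This set is closed, so it contains $\Gamma$. The image of $\Gamma$ in $M$ is the $d$-ball of radius $T$, which proves (10).

### 4.3 Case (b)

Start a trajectory at $\iota(\varepsilon e_1)$, and set
$$E=P^2+\varepsilon c\,u_2^2+|w|^2+\varepsilon^2 .$$
Then $E(0)=O(\varepsilon^2)$. We have $u''=O(\sqrt E)$ and $H_1P=O(|P|+\varepsilon)$. Thus (11) and (12) give
$$\dot P=-cu_2+O(\sqrt E),\qquad \varepsilon\dot u_2=u_1P+O(\varepsilon|u''|)=u_1P+O(E),\qquad \tfrac{d}{dt}|w|^2=O(E).$$
Since $\dot c=O(1)$, it follows that
$$\dot E=2cPu_2(u_1-1)+O(E).$$

As long as $E\le\varepsilon^{3/2}$, we have $u_2^2+|u''|^2=O(\sqrt\varepsilon)$. By continuity from $u_1(0)=1$, this gives $1-u_1=O(\sqrt\varepsilon)$. Also $Pu_2=O(E/\sqrt\varepsilon)$, so $\dot E=O(E)$. Gronwall's lemma and a continuity argument give $E=O(\varepsilon^2)$ on $[-T,T]$.

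Thus $u\to e_1$ uniformly, and
$$\gamma(\pm T)\in\mathcal L_{\pm T}(\rho_0).$$
Points $\rho\in\Sigma\setminus\Sigma_0$ accumulate at $\rho_0$ and satisfy $\mathcal L_{\pm T}(\rho)=\{\rho\}$. A diagonal argument gives $\gamma(0)\in\mathcal L_{\pm T}(\rho_0)$.

Let $U_r$ be the ball of radius $r$ about $\rho_0$ in coordinates in which $\Sigma$ is linear. Since $\Sigma$ has codimension $m\ge2$, the set $U_r\setminus\Sigma$ is connected. Computed in $U$, the set
$$\mathcal L_{\pm T}(\rho_0)=\bigcap_{r\text{ small}}\overline{\exp(\pm TH_{\sqrt a})(U_r\setminus\Sigma)}$$
is a decreasing intersection of compact connected sets. It is therefore a connected subset of the interval $\Gamma$. It contains $\gamma(0)$ and $\gamma(\pm T)$, hence the segment between them. This proves (10).

### 4.4 Case (c)

Let $\mathfrak g_1\oplus\mathfrak g_2$ be the Lie algebra. Use the left trivialization $(x,p,\nu)\in X\times\mathfrak g_1^*\times\mathfrak g_2^*$. Along $\sum u_iH_i$, the base point follows the control $u$, while $\dot p=J_\nu u$ and $\dot\nu=0$. The skew matrix $J_\nu$ is linear in $\nu$ and is nonzero for $\nu\ne0$.

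Let $\rho_0=(x,0,\nu)$, let $V=\ker J_\nu$, and let $\pi$ be the orthogonal projection onto $V$. The $d$-ball of radius $T$ consists of the points $(xg,0,\nu)$, where $g$ lies in the sub-Riemannian ball of radius $T$ of the subgroup generated by $V$.

That subgroup has step at most 2, so its length minimizers are normal [ABB, Ch. 12]. Hence $g$ is reached at time $T$ by a control
$$\bar u(t)=e^{t\pi J_{\nu'}\pi}v,\qquad v\in V,\quad |v|\le1,\quad \nu'\in\mathfrak g_2^*.$$

Choose $v'\perp V$ with $|v+v'|=1$. The trajectory of $H_{\sqrt a}$ starting at $(x,\varepsilon(v+v'),\nu+\varepsilon\nu')$ has a unit control satisfying
$$\varepsilon\dot u^\varepsilon=(J_\nu+\varepsilon J_{\nu'})u^\varepsilon .$$
Every weak limit $u$ of $u^\varepsilon$ satisfies $J_\nu u=0$ and $\pi u(t)=v+\int_0^t\pi J_{\nu'}u$. So $u=\bar u$. Weak convergence of bounded controls implies convergence of endpoints. Thus $(xg,0,\nu)\in\mathcal L_T(\rho_0)$, which proves (10).

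### 4.5 Data with a single singular direction

Let $\mathcal F=\{v\in L^2:WF(v)\subset\mathbb R^+\rho_0\}$. It is a Fréchet space, with seminorms $\|v\|$ and $\|R_jv\|$ for countably many pseudodifferential operators $R_j$ microsupported away from $\mathbb R^+\rho_0$.

Let $Q\in\Psi^1(\mathbb R\times X)$ be compactly supported and elliptic at a point $(t,0,\rho)$ such that $(t,0,\rho,\rho_0)\in\overline\Lambda$. We claim that $\{v\in\mathcal F:Q\mathsf Cv\in L^2\}$ is meagre.

Otherwise, one of the closed symmetric convex sets $\{\|Q\mathsf Cv\|\le l\}$, $l\in\mathbb N$, has nonempty interior. Then, for some $J$,
$$\|Q\mathsf Cv\|\le C\Big(\|v\|+\sum_{j\le J}\|R_jv\|\Big)\qquad\text{for all }v\in C^\infty(X).$$
By mollification, $Q\mathsf Cv\in L^2$ for every $v\in L^2$ whose wave front set is close enough to $\mathbb R^+\rho_0$.

Choose $(t_1,\tau_1,\rho_1,\rho_1')\in\Lambda$ close to $(t,0,\rho,\rho_0)$, and choose $v\in L^2\setminus H^1$ with $WF(v)=\mathbb R^+\rho_1'$. Then $u=\mathsf Cv$ is $H^1$ at $(t_1,\tau_1,\rho_1)$.

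By (1), $WF(u)$ lies in the cones over two bicharacteristics, which are exchanged by time reversal. Hörmander's theorem and evenness give $u\in H^1_{\rm loc}(\mathbb R\times X)$. So $u(r)$ and $u(2r)$ are in $H^1(X)$ for some $r$. By §3.2,
$$v=2\mathsf C(r)u(r)-u(2r)\in H^1,$$
a contradiction. This proves the claim.

Countably many such $Q$ suffice to test the wave front set at all the points in question. Baire's theorem gives $u_0\in\mathcal F$ such that $(t,0,\rho)\in WF(\mathsf Cu_0)$ whenever $(t,0,\rho,\rho_0)\in\overline\Lambda$. In particular $u_0$ is not smooth. Together with (1) and (10), this proves (3). ∎

## 5. Proof of Theorem 3

The example contains two obstacles. Abnormal extremals can go around them, while singularities leave a shadow.

### 5.1 The example

Let $\mathcal N$ be a compact Heisenberg 3-manifold with invariant fields $Y_4,Y_5$, normalized so that $Z=[Y_4,Y_5]$ generates a free $2\pi$-periodic circle action. Put $g(r)=e^{-1/r}$ for $r>0$ and $g(r)=0$ otherwise. Define
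$$f_0(x)=g(x_1+3)\,g(-1-x_1)\,g(1-x_2),\qquad f(x)=f_0(x_1,x_2)-f_0(-x_1,x_2).$$
Then $\partial_2f_0\le0$, and $|\partial^\alpha f_0|\le C_{\alpha,\eta}f_0^{1-\eta}$ for every $\eta\in(0,1)$.

On $X=\mathbb R^2_x\times\mathbb T_w\times\mathcal N$, take
$$A=-\partial_{x_1}^2-\partial_{x_2}^2-(\partial_w+f(x)Z)^2-Y_4^2-Y_5^2 .$$
The structure is complete, of corank 1 and step 2.

Over the complement of $\operatorname{supp}f$, moving $x$ while fixing all other coordinates of a point of $\Sigma$ gives an abnormal extremal. The points $x^\pm=(\pm4,0)$ are joined in this complement by a smooth curve of length close to $6+2\sqrt2<9$. Let $\rho_\pm$ be the endpoints of such a lift.

Decompose into joint eigenspaces of $-i\partial_w$, $-iZ$ and $-Y_4^2-Y_5^2$, with eigenvalues $j=(k,\zeta,\ell)$. Here $\zeta\in\mathbb Z$, and $\ell\ge|\zeta|$ because $\|(Y_4\pm iY_5)v\|^2\geq0$. Then $A$ is the direct sum of the operators
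$$A_j=-\Delta_x+(k+\zeta f)^2+\ell\quad\text{on }L^2(\mathbb R^2).$$
Put $A_j^0=-\Delta_x+k^2+\ell$.

Let $\beta_\pm$ be real cutoffs equal to 1 near $x^\pm$, supported within distance $1/5$ of $x^\pm$, and exchanged by $x_1\mapsto-x_1$. Fix a real $\tilde\chi\in C_c^\infty((-5,5))$ equal to 1 on $[0,4]$.

### 5.2 The shadow

**Lemma 6.** *For every $s_0\ge1$ there is $\delta>0$ such that*
$$\|\beta_+e^{-ishA_j}\tilde\chi(h^2A_j^0)\beta_-\|=O(h^\infty),$$
*uniformly for $|s|\le s_0$, $k\zeta\ge0$ and $\ell\ge|\zeta|\ge1/(3\delta h)$.*

*Proof.* By complex conjugation we may assume $s\ge0$. We may also assume $h^2(k^2+\ell)\le5$, since otherwise the operator is zero. Then $h|\zeta|\le5/h$.

*Step 1: a truncated potential.* Let $\Theta$ be smooth and nondecreasing, with $\Theta(r)=r$ for $r\le8$ and $\Theta$ constant for $r\ge9$. Set
$$V_0=h^2\big((k+\zeta f_0)^2+\ell\big),\qquad W=\Theta(V_0),\qquad q=|\xi|^2+W(x).$$
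Since $k\zeta\ge0$, we have $\partial_2W\le0$.

Let $\mathscr S$ be the class of symbols whose derivatives of every order are $O(h^{-\eta})$ for every $\eta>0$. On $\{V_0\le9\}$ we have $h|\zeta|f_0\le3$, and hence $|\partial^\alpha(h\zeta f_0)|\le C(h|\zeta|)^\eta$. So $W\in\mathscr S$.

For $b\in\mathscr S$, the symbol $h^\eta b$ is bounded in $S(1)$. The Weyl calculus and the sharp Gårding inequality therefore hold in $\mathscr S$ with a loss of $h^{-\eta}$.

Let $u(s)$ solve
$$ih\partial_su=(-h^2\Delta+W)u,\qquad u(0)=\tilde\chi(h^2A^0_j)\beta_-v,\qquad\|v\|=1 .$$

*Step 2: an escape function.* Let $\theta$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. With $\kappa=1/(24s_0)$, put
$$\phi_1=\theta\big(4(x_2-2s\xi_2)-1\big),\qquad \phi_2=\theta\big(x_1+\tfrac52\big)\,\theta\Big(x_1+1+\frac{1-x_2}{\kappa}\Big).$$
Since $(\partial_s+H_q)(x_2-2s\xi_2)=2s\,\partial_2W\le0$, we have $(\partial_s+H_q)\phi_1\le0$.

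Choose $\delta$ so that $f_0>9\delta$ on $[-\frac52,-\frac32]\times(-\infty,1-\frac\kappa2]$. On $\{q\le7\}$ we have $|\xi|\le3$ and $f_0\le9\delta$. So, on this set, the term of $H_q\phi_2$ in which the first factor is differentiated vanishes.

The other term can be positive only if $x_2\ge1+\kappa x_1\ge\frac34$ and $\xi_2<\kappa\xi_1\le3\kappa$. In that case $x_2-2s\xi_2\ge\frac12$, so $\phi_1=1$. Hence $H_q\phi_2\le K\phi_1$ on $\{q\le7\}$, for some constant $K$. It follows that
$$\phi=\theta(q-6)+\big(1-\theta(q-6)\big)e^{-s}(K\phi_1+\phi_2)$$
satisfies
$$(\partial_s+H_q)\phi\le0\qquad\text{for }0\le s\le s_0.$$
Moreover $\phi\in\mathscr S$, and $\phi=1$ for $|\xi|\ge3$. At $s=0$ it vanishes on $\{|x-x^-|\le\frac14,\ q\le6\}$, which is a uniform neighbourhood of the microsupport of $u(0)$.

*Step 3: propagation.* Consider smooth nondecreasing functions $\psi$ that vanish near $(-\infty,0]$. For each of them, $\operatorname{Op}_h(\psi(\phi))u=O(h^\infty)$ at $s=0$.

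The $s$-derivative of $\|\operatorname{Op}_h(\psi(\phi))u\|^2$ is the quadratic form of an operator with symbol $(\partial_s+H_q)\psi(\phi)^2\le0$, modulo $h\mathscr S$. Let $\tilde\psi$ be another such function, equal to 1 near $\operatorname{supp}\psi$. We may insert $\operatorname{Op}_h(\tilde\psi(\phi))$ on both sides of that operator, at a cost of $O(h^\infty)$. The sharp Gårding inequality then gives
$$\frac d{ds}\|\operatorname{Op}_h(\psi(\phi))u\|^2\le Ch^{1/2}\|\operatorname{Op}_h(\tilde\psi(\phi))u\|^2+O(h^\infty).$$
By induction on the power of $h$, we get $\operatorname{Op}_h(\psi(\phi))u=O(h^\infty)$ on $[0,s_0]$ for every $\psi$.

The functions $\theta(W-7)$ and $\theta(2\phi_2-1)$ belong to $\mathscr S$ and are supported in $\{\phi\ge e^{-s_0}/2\}$. Therefore
$$\|u(s)\|_{L^2(\Omega)}=O(h^\infty),\qquad \Omega=\{V_0\ge8\}\cup\{x_1\ge0,\ x_2\le1\}.$$

The true potential $h^2((k+\zeta f)^2+\ell)$ is $O(h^{-2})$, and it equals $W$ outside $\Omega$. Duhamel's formula gives $e^{-ishA_j}u(0)=u(s)+O(h^\infty)$. Since $\operatorname{supp}\beta_+\subset\Omega$, the lemma follows. ∎

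### 5.3 Return to the wave equation

Fix $T$, and take $\delta$ from Lemma 6 with $s_0=T+1$. Let $\chi$ range over a bounded subset of $C_c^\infty((\frac14,4))$. We claim that
$$\|\beta_+\chi(h^2A_j)e^{it\sqrt{A_j}}\beta_-\|=O(h^\infty)\qquad\text{for }|t|\le T,\quad h|\zeta|\ge\frac1{3\delta}.\tag{13}$$

Write $\tilde\chi(h^2A_j)$ as an integral of $\cos(rh\sqrt{A_j})$ against a Schwartz function of $r$. Since $f=0$ near $\operatorname{supp}\beta_-$, finite propagation speed in $\mathbb R^2$ gives
$$\tilde\chi(h^2A_j)\beta_-=\tilde\chi(h^2A_j^0)\beta_-+O(h^\infty).$$
By Fourier inversion,
$$\chi(h^2A_j)e^{it\sqrt{A_j}}=\int c_h(s)e^{-ishA_j}ds,\qquad c_h(s)=\frac1{2\pi h}\int\chi(E)e^{i(t\sqrt E+sE)/h}dE .$$
We have $c_h=O(1/h)$. Non-stationary phase gives $\int_{|s|\ge s_0}|c_h|=O(h^\infty)$. Since $\chi=\chi\tilde\chi$, Lemma 6 proves (13) when $k\zeta\ge0$.

The reflection $x_1\mapsto-x_1$ exchanges $\beta_+$ and $\beta_-$ and conjugates $A_{(k,\zeta,\ell)}$ to $A_{(k,-\zeta,\ell)}$. Reflecting and taking adjoints proves (13) when $k\zeta<0$.

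Let $\chi_0\in C_c^\infty((-2,2))$ equal 1 on $[-1,1]$. Split $\mathsf S=\mathsf S_1+\mathsf S_2$, where
$$\mathsf S_1(t)=\bigoplus_{j:\ \zeta\neq0}\chi_0\Big(\frac{A_j}{\delta^2\zeta^2}\Big)\frac{\sin (t\sqrt{A_j})}{\sqrt{A_j}}.$$

Decompose each summand dyadically in $A_j\sim h^{-2}$. A nonzero piece has $h|\zeta|\ge1/(3\delta)$ and $|\zeta|\le\ell\le4h^{-2}$. So (13) applies to it, and powers of $\partial_t$, $A_j$ and $\zeta$ cost only powers of $1/h$. Summing over $h$, we find that
$$\beta_+(A-Z^2)^{l}\,\partial_t^{l'}\mathsf S_1(t)\,(A-Z^2)^{l}\beta_-$$
is bounded on $L^2$ for all $l,l'$, uniformly for $|t|\le T$. Since $A-Z^2$ is elliptic, the kernel of $\mathsf S_1$ is smooth for $|t|<T$ near the base points of $(\rho_+,\rho_-)$.

Trivialize the circle bundle near the base point of $\rho_+$, so that $Z=\partial_z$. The partial Fourier transform in $(t,z)$ of the kernel of $\mathsf S_2$ is supported in $\{|\tau|\ge\delta|\zeta|\}$. Its wave front set therefore lies in the same cone. Since $\langle\rho_+,Z\rangle\ne0$, it does not contain $(t,0,\rho_+,\rho_-)$.

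Points with $\tau\ne0$ are excluded by ellipticity, because $a(\rho_+)=0$. As $T$ was arbitrary, the first assertion is proved.

For a closed example, cut off $f$ outside a large disc and replace $\mathbb R^2$ by a larger flat torus. By finite propagation speed for each $A_j$, the kernel near $(x^+,x^-)$ is unchanged for $|t|\le T+1$. ∎
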